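\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\st}[1]{{}^{*}\!#1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nor}{\operatorname{Nor}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\thesubsection}{\arabic{section}.\Alph{subsection}}

\begin{document}

\title[Sublinear classification of Heintze groups]{Sublinear large-scale classification of negatively curved homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

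\begin{abstract}
Pallier proved that sublinearly biLipschitz equivalences (SBE) distinguish the rank one symmetric spaces. We treat all negatively curved homogeneous spaces. Two purely real Heintze groups are isomorphic as soon as they are SBE with an error term $u$ such that $\liminf u(r)/\log r=0$, and this condition on $u$ is optimal. In particular, quasiisometric purely real Heintze groups are isomorphic, as had been conjectured. For arbitrary sublinear errors, we classify the groups whose weight spaces are abelian.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Main definitions and results}
A function $u:\R_{\ge0}\to\R_{\ge1}$ is \emph{admissible} if it is nondecreasing, $u(2r)=O(u(r))$ and $u(r)=o(r)$. The following notion is due to Cornulier \cite{Cor11,Cor19}. For $u=1$ it is that of a quasiisometry.

\begin{definition*}
Let $X,Y$ be pointed metric spaces, and write $|\cdot|$ for distances to the base-points. A map $\Phi:X\to Y$ is an \emph{$O(u)$-SBE} if there is $C$ such that $d(y,\Phi(X))\le Cu(|y|)$ for all $y\in Y$ and, for all $x,x'\in X$,
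\[
C^{-1}d(x,x')-Cu(|x|\vee|x'|)\le d(\Phi x,\Phi x')\le Cd(x,x')+Cu(|x|\vee|x'|).
\]
\end{definition*}

Pallier showed that an SBE between hyperbolic spaces has a sublinearly quasiM\"obius boundary map. He deduced that SBE rank one symmetric spaces are homothetic \cite[Theorems 1 and 2]{Pal18}. Our aim is to extend this classification beyond symmetric spaces.

Every homogeneous manifold of negative curvature is a group $S=N\rtimes_\alpha\R$ with a left-invariant metric, where $N$ is simply connected nilpotent and $\alpha$ is an expanding derivation \cite{Hei}. Up to quasiisometry one may assume that the eigenvalues of $\alpha$ are real and positive \cite{Cor18}. Then $S$ is a \emph{purely real Heintze group}. We always normalize the smallest eigenvalue to be $1$.

\begin{theoremintro}\label{th:main}
Let $u$ be an admissible function with $\liminf_{r\to+\infty}u(r)/\log r=0$. Two purely real Heintze groups which are $O(u)$-SBE are isomorphic.
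\end{theoremintro}

The statement fails for every other admissible $u$. Indeed, let $S_\infty$ be obtained from $S$ by replacing $\alpha$ with its semisimple part. Then $S$ and $S_\infty$ are $O(\log)$-SBE \cite[Theorem 4.4]{Cor11}, and they are not isomorphic unless $\alpha$ is semisimple. Taking $u=1$ gives the

\begin{corollary*}
Two purely real Heintze groups are quasiisometric if and only if they are isomorphic.
\end{corollary*}

This is Conjecture H3 in \cite{KLN}, and the negatively curved case of \cite[Conjecture 19.113]{Cor18}. It was known for groups of Carnot type (Pansu \cite{Pan}, Carrasco Piaggio \cite{Car}), for abelian $N$, and for diagonalizable derivations of Heisenberg groups (Xie \cite{Xie14,Xie15}). Further families are treated in \cite{CS,KLN,DFX}. In general, the characteristic polynomial of $\alpha$ \cite{CS} and the quasiisometry class of $N$ \cite{KLN} were known to be invariants. We use none of these results, nor the classification of nilpotent groups announced in \cite{Das}.

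For larger errors, Pallier asked whether SBE groups $S,S'$ satisfy $S_\infty\simeq S'_\infty$ \cite{Pal20}. He proved this when both nilradicals are abelian \cite{Pal20}, and when $S$ is a real hyperbolic space or the complex hyperbolic plane \cite{Pal21}. Let $N_\lambda$ denote the generalized eigenspaces of $\alpha$ in the Lie algebra of $N$.

\begin{theoremintro}\label{th:all}
Let $u$ be any admissible function, and let $S=N\rtimes_\alpha\R$ and $S'=N'\rtimes_{\alpha'}\R$ be $O(u)$-SBE purely real Heintze groups.
\begin{enumerate}
\item If $[N'_\lambda,N'_\lambda]=0$ for all $\lambda$, then $S_\infty\simeq S'_\infty$.
\item If $[N_\lambda,[N_\lambda,N_\lambda]]=0$ and $[N'_\lambda,[N'_\lambda,N'_\lambda]]=0$ for all $\lambda$, then $\alpha$ and $\alpha'$ have the same characteristic polynomial.
\end{enumerate}
\end{theoremintro}

Part (1) contains the main theorem of \cite{Pal20}. It applies, for any $N'$, when $\alpha'$ has simple spectrum or when no eigenvalue is twice another. Part (2) applies to all two-step nilradicals, so it contains \cite[Theorem 2]{Pal18}. We do not settle Pallier's question in full: for $u\ge\log$ it remains open, already for groups of Carnot type.

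\subsection{Method}
We differentiate the boundary map along one vector at a time, until it preserves the cosets of a complete flag of subgroups. The key step turns this flag into a flag of \emph{ideals}. Along ideals the map can be averaged, and its mean in exponential coordinates is a Lie algebra isomorphism. A last differentiation shows that this isomorphism intertwines $\alpha$ and $\alpha'$. Over $T$ scales, differentiation is accurate to a negative power of $T$, while the distortion is $e^{O(u(T))}$. This is the origin of the threshold $\log$. We record the errors in an ordered field where $T^{o(1)}$ is finite and $T^{-\eps}$ is zero.

Several ingredients are borrowed. The length--area argument and the preservation of the lowest foliation go back to Pansu, see \cite{Pan,Car,Pal20}. The use of normalizers is due to Carrasco Piaggio and Sequeira \cite{CS}. Lemma \ref{lem:height} follows an idea of Le Donne and Xie \cite{LX}. Averaging over translates of a map appears in Shalom \cite{Sha} and Dymarz--Xie \cite{DX}. Section \ref{sec:diff} is a form of coarse differentiation, compare \cite{EFW}, and uses Mautner's argument.

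\tableofcontents

\section{Background}

\subsection{Graded groups}
Let $k$ be $\R$ or the ordered field defined in \ref{ss:field}. A \emph{graded group} is a finite-dimensional Lie algebra $G=\bigoplus_{\lambda>0}G_\lambda$ over $k$, graded by positive real \emph{weights}, with the Campbell--Hausdorff product. Sums and integrals in $G$ refer to its vector space structure. A \emph{subgroup} is always a graded subalgebra. Fix Euclidean norms and set
\[
\|x\|=\max_\lambda|x_\lambda|^{1/\lambda},\qquad Q(G)=\sum_\lambda\lambda\dim G_\lambda .
\]
The balls of $\|\cdot\|$ centered at the identity are convex. \emph{Bounded} means bounded by an element of $k$, so bounded polynomials are constant.

\begin{lemma}\label{lem:pi}
Let $K$ be a subgroup of $G$, with a graded linear complement $W$.
\begin{enumerate}
\item There is a polynomial map $\pi_K:G\to W$ such that $\pi_K(x)$ is the only point of $xK\cap W$. Its linear part is the projection along $K$, and $\|\pi_K(x)\|\le C\|x\|$.
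\item If all weights are $\ge\lambda$ and $K$ is generated by $G_\lambda$, there is a real $\kappa>1$ such that $|\pi_K(yg)-\pi_K(y)|\le C\|g\|^{\lambda\kappa}$ for $y,g$ in any given bounded set.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(w,a)\mapsto wa$ on $W\times K$ is $w+a$ plus brackets. It can be inverted weight by weight, by weighted homogeneous polynomials. For (2), write $g=g_1g_\lambda$. Then $g_1$ only involves weights $>\lambda$, and $\pi_K(yg)=\pi_K(yg_1)$.
\end{proof}

\subsection{Boundary maps}
Let $S=N\rtimes_\alpha\R$ be a purely real Heintze group, and view $N=\bigoplus N_\lambda$ as a graded group. Put $Q=Q(N)$ and $\delta_t=e^{t\alpha}$. The law of $S$ is $(x,t)(y,s)=(x\,\delta_ty,t+s)$. We call $t$ the \emph{height} of $(x,t)$, and write $x=(x,0)$ and $a_t=(1,t)$. Choose the Euclidean norm so that $|\delta_tx|$ increases with $t$. Define $\varrho(x)=e^t$ when $|\delta_{-t}x|=1$, and $\varrho(x,y)=\varrho(x^{-1}y)$. This is a quasimetric, whose balls $B(x,r)$ have volume $cr^Q$, and
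\begin{equation}\label{eq:gauges}
\bigl(\|x\|/\varrho(x)\bigr)^{\pm1}\le C(1+|\log\varrho(x)|)^C.
\end{equation}
The boundary of $S$ is $N\cup\{\infty\}$. On compact subsets of $N$, visual metrics are equivalent to powers of $\varrho$. We use the letters $\delta$ and $\varrho$ in $S'$ as well.

From now on fix an $O(u)$-SBE $S\to S'$. We need two facts about its boundary map $\varphi$, which also hold for $\varphi^{-1}$.
\begin{itemize}
\item It is a H\"older homeomorphism \cite[Theorem 1.7]{Cor19}.
\item There is $\Lambda$ such that, for four points which are close enough and at mutual distances $\ge r$, their cross-ratio $\chi$ and that of their images $\chi'$ satisfy \cite[Theorem 1]{Pal18}
\[
\Lambda^{-1}\log^+\chi-\Lambda u(|\log r|)\le\log^+\chi'\le\Lambda\log^+\chi+\Lambda u(|\log r|).
\]
\end{itemize}
After translations, $\varphi$ is a homeomorphism between neighborhoods of $1$ in $N$ and in $N'$, with $\varphi(1)=1$. We work near $1$, and extend $\varphi$ elsewhere to any Borel map $N\to N'$.

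At scale $r$, write $a\lesssim b$ for $a\le e^{Cu(|\log r|)}b$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Fixing the fourth point, we get
\[
\varrho(x,z)=r,\quad\varrho(x,y)\ge r/C\quad\Longrightarrow\quad\varrho(\varphi x,\varphi z)\lesssim\varrho(\varphi x,\varphi y).
\]
(If $\varrho(y,z)$ is less than a high power of $r$, use the first fact instead.) Let $R(x,r)$ be the maximum of $\varrho(\varphi x,\varphi z)$ over $z\in B(x,r)$. It follows that
\begin{equation}\label{eq:round}
\begin{gathered}
\varphi(B(x,r))\text{ contains a ball centered at $\varphi x$ of radius}\asymp R(x,r),\\
R(y,r')\asymp R(x,r)\ \text{ when $(r'/r)^{\pm1}$ and $\varrho(x,y)/r$ are bounded.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:area}
One has $Q=Q'$. For any fixed small ball $B$ near $1$, as $r\to0$,
\[
\int_BR(x,r)^Q\,dx\lesssim r^Q,\qquad\int_BR(x,r)\,dx\ge r|\log r|^{-C}.
\]
\end{lemma}

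\begin{proof}
By \eqref{eq:round}, $R(x,r)^{Q'}\asymp\vol\varphi(B(x,r))$, so $\int_BR^{Q'}\lesssim r^Q$ by Fubini. Let $v\ne0$ be a small vector with $\alpha v=v$, and let $n=\lceil1/r\rceil$. For a left-invariant Riemannian metric, the distance from $\varphi(x)$ to $\varphi(xv)$ is bounded below. By \eqref{eq:gauges} it is at most $|\log r|^C\sum_{j<n}R(x(jv/n),r)$. Integrating over a smaller ball gives the second inequality. H\"older's inequality now gives $r^{Q'}\le r^{Q-o(1)}$, so $Q'\ge Q$. The situation is symmetric.
\end{proof}

If $Q=1$, then $N=N'=\R$ and both theorems are clear. We assume that $Q>1$.

\subsection{A field of moderate numbers}\label{ss:field}
Let $\st\R$ be an ultrapower of $\R$ over the integers, see \cite{Gol}. An \emph{internal} set, map or measure is a sequence of Borel ones, modulo the ultrafilter. Usual theorems apply to them term by term.

Fix an infinite $T\in\st\R_{>0}$. A number $x$ is \emph{moderate} if $|x|\le T^\eps$ for every real $\eps>0$. It is \emph{negligible}, written $x\approx0$, if $|x|\le T^{-\eps}$ for some real $\eps>0$. For instance $\log T$ is moderate. Let $k$ be the ordered field of moderate numbers modulo negligible ones. Real powers of positive elements make sense in $k$.

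A maximal subfield of the ring of moderate numbers containing $\R$ is real closed, and $k$ is algebraic over its image. So it maps isomorphically onto $k$, and we use it to embed $k$ in $\st\R$. Then a graded group $G$ over $k$ consists of the moderate points of $\st G=G\otimes_k\st\R$, modulo $\approx$. By Tarski's principle, a finite system of real polynomial equations with a solution in $k$ has a solution in $\R$.

\begin{lemma}[Uniformity]\label{lem:unif}
Let $P$ be an internal set and $e:P\times\st\R^n\to\st\R$ an internal function. Assume $e(p,w)\approx0$ for all $p$ and all moderate $w$. Then there is a real $\eps>0$ such that $|e(p,w)|\le T^{-\eps}$ for all $p$ and all $|w|\le T^\eps$.
\end{lemma}

\begin{proof}
Otherwise the nested internal sets $\{(p,w):|w|\le T^{1/j},\ |e(p,w)|>T^{-1/j}\}$ are all nonempty. They have a common point by countable saturation.
\end{proof}

A map $G\to G'$ is \emph{internal} if it is induced by an internal map $\st G\to\st G'$, which we denote by the same letter. By Lemma \ref{lem:unif}, \emph{an identity or inequality between such maps which holds over $k$ remains true, up to an error $T^{-\eps}$, for arguments of size at most $T^\eps$. This is uniform in internal families.}

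\section{Lipschitz maps between graded groups}

In this section all groups are over $k$. For a map $f:G\to G'$ and $x\in G$, put
\[
f^x(g)=f(x)^{-1}f(xg).
\]

\begin{definition}
The map $f$ is \emph{$L$-Lipschitz}, with $L\in k$, if $\|f^x(g)\|\le L\|g\|$ for all $x,g$. It is an \emph{equivalence} if it is bijective and $f^{\pm1}$ are internal and Lipschitz. It \emph{carries} a subgroup $K$ to a subgroup $K'$ if $f(xK)=f(x)K'$ for all $x$.
\end{definition}

If an equivalence $f$ carries $K\lhd K_1$ to $K'\lhd K_1'$, then each $f^x$ induces an equivalence $K_1/K\to K_1'/K'$. To see this, lift increments by a graded linear section.

\subsection{Preserved subgroups}

\begin{lemma}\label{lem:line}
Let $\gamma:k\to k^n$ be internal.
\begin{enumerate}
\item If $|\gamma(s)-\gamma(s')|\le C|s-s'|^\kappa$ on $[0,1]$ for a real $\kappa>1$, then $\gamma(0)=\gamma(1)$.
\item If $\gamma$ is additive, then it is linear.
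\end{enumerate}
Moreover, an internal Lipschitz group homomorphism is a graded homomorphism of Lie algebras over $k$.
\end{lemma}

\begin{proof}
The hypotheses hold up to $T^{-\eps}$ for arguments of size at most $T^\eps$. Put $m=\lfloor T^{\eps/2}\rfloor$. For (1), cut $[0,1]$ into $m$ equal parts. For (2), we get $\gamma(j/m)\approx j\gamma(1/m)\approx(j/m)\gamma(1)$ when $j/m$ is moderate, and these fractions represent all of $k$.

A group homomorphism $A$ is additive and preserves brackets, by the Malcev correspondence. So it is linear by (2). If $w$ has weight $\lambda$, the inequality $\|sAw\|\le L\|sw\|$ for all $s\in k$ forces $Aw$ to have weight $\lambda$.
\end{proof}

Let $\Nor(K)$ be the normalizer of $K$. Let $K^\circ$ be the largest ideal of $G$ contained in $K$.

\begin{lemma}\label{lem:rigid}
Let $\psi:G\to G$ be Lipschitz. If $\psi(y)\in yK$ for all $y$, then $\psi(y)\in yK^\circ$ for all $y$.
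\end{lemma}

\begin{proof}
Let $b=y^{-1}\psi(y)\in K$. Then $\psi^y(g)\in(b^{-1}gb)K$. Take $g=sw$ with $w\in G_\lambda$. By Lemma \ref{lem:pi}, the component of weight $\nu$ of $\pi_K(s\operatorname{Ad}(b^{-1})w)$ is $O(|s|^{\nu/\lambda})$. It is polynomial in $s$, so its linear term vanishes when $\nu>\lambda$. Since $\operatorname{Ad}(b^{-1})w-w$ only involves weights $>\lambda$, this vector lies in $K$. Hence $[b,G]\subset K$.

Thus the hypothesis holds for the subgroup $\{b\in K:[b,G]\subset K\}$. This subgroup contains $K^\circ$, and is smaller than $K$ unless $K$ is an ideal. Iterate.
\end{proof}

\begin{lemma}\label{lem:carry}
Let $f:G\to G'$ be an equivalence between nontrivial groups.
\begin{enumerate}
\item The groups have the same lowest weight $\lambda$, and $f$ carries the subgroup generated by $G_\lambda$ to the one generated by $G'_\lambda$.
\item If $f$ carries $K$ to $K'$, then it carries $\Nor(K)$ to $\Nor(K')$ and $K^\circ$ to $K'^\circ$.
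\item One has $\dim G=\dim G'$ and $Q(G)=Q(G')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, one inclusion or inequality is enough in each case.

(1) Let $\lambda$ be the least weight occurring in either group, say in $G$. Let $H'$ be generated by $G'_\lambda$. For $w\in G_\lambda$, Lemmas \ref{lem:pi}(2) and \ref{lem:line}(1) applied to $s\mapsto\pi_{H'}(f^x(sw))$ give $f^x(w)\in H'$. As $f$ is injective, $G'_\lambda\neq0$. Elements of the subgroup generated by $G_\lambda$ are finite products of such $w$.

(2) Let $g\in\Nor(K)$ and $g'=f^x(g)$. Every $a'\in K'$ is $f^x(a)$ for some $a\in K$, and $f^{xa}(g)\in a'^{-1}g'K'$ because $ag\in gK$. So the polynomial $a'\mapsto\pi_{K'}(a'^{-1}g')$ is bounded on $K'$, hence constant. Thus $K'g'K'=g'K'$, and $g'\in\Nor(K')$.

For $a\in K^\circ$, the Lipschitz map $y\mapsto f(af^{-1}(y))$ preserves each coset $yK'$. Lemma \ref{lem:rigid} gives $f(ax)\in f(x)K'^\circ$.

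(3) Convolution at a negligible scale gives smooth representatives of $f^{\pm1}$. Their composite moves the points of the unit ball of $\st G$ negligibly, so its image has an interior point by Brouwer's theorem. Sard's theorem gives $\dim G\le\dim G'$.

Next let $r=T^{-\eps}$ with $\eps$ small. The unit ball contains an $r$-separated set with $r^{-Q(G)}/C$ points, where $C$ is moderate. Its image is $r/C$-separated and lies in a ball of radius $C$, so it has at most $C'r^{-Q(G')}$ points, with $C'$ moderate. Hence $Q(G)\le Q(G')$.
\end{proof}

\subsection{From chains of subgroups to chains of ideals}
A \emph{chain} is a sequence of subgroups $1=K_0\lhd K_1\lhd\dots\lhd K_r=G$ in which each $K_{i+1}/K_i$ has at most one weight, and so is abelian. It is \emph{complete} if these quotients have dimension at most $1$. It is \emph{central} if all $K_i$ are ideals; then $K_{i+1}/K_i$ is central in $G/K_i$.

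\begin{proposition}\label{prop:central}
An equivalence $f$ which carries a chain $(K_i)$ to a chain $(K_i')$ also carries a central chain to a central chain. If the given chains are complete, the new ones are complete, do not depend on $f$, and are stable under any derivation stabilizing the given ones.
\end{proposition}

\begin{proof}
It suffices to show that $f$ carries a nontrivial central subgroup $W$, with a single weight, to another such subgroup. One then passes to $G/W$ with the chain $(K_iW/W)$, and argues by induction.

Let $i$ be the last index with $K_i^\circ=1$, and let $\lambda$ be the weight of $K_{i+1}/K_i$. By Lemma \ref{lem:carry} these are the same in $G'$. Put
\[
I=K_{i+1}^\circ,\qquad J=I\cap K_i,\qquad Z=I_\lambda,
\]
and likewise in $G'$. The ideals $[I,I]$ and $\bigoplus_{\nu>\lambda}I_\nu$ lie in $K_i$, so they vanish. Hence $I$ is abelian, $Z$ is central, $Z\cap K_i=1$ and $I=J\oplus Z$. The map $f$ carries $I,J$ to $I',J'$. If $J=1$, take $W=Z$.

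Otherwise let $W=[G,J]_\lambda\subset Z$, and define $W'$ likewise. A nonzero vector of highest weight in $J$ is not central, and its brackets lie in $Z$. So $W\ne1$. For $z\in Z$ write
\[
\psi_z(y)=f(f^{-1}(y)z)=y\,b_z(y),\qquad b_z(y)\in I'.
\]
The $\psi_z$ have a common Lipschitz constant, $\|b_z(y)\|\le L\|z\|$, and
\begin{equation}\label{eq:b}
b_z(yg)=g^{-1}\,b_z(y)\,\psi_z^y(g).
\end{equation}
So for fixed $z$, $b_z(yg)-b_z(y)$ tends to $0$ with $g$, uniformly in $y$.

Let $\beta_z$ be the $Z'$-component of $b_z$. It is invariant under right multiplication by $J'$, since $\psi_z$ permutes the cosets of $J'$. The space $W'$ is spanned by central brackets $[g,a]$ with $a\in J'$. Such a bracket is the group commutator of $sg$ and $a/s$, for every $s\ne0$. Letting $s\to0$ in $k$, we see that $\beta_z$ is invariant under $W'$.

On each coset of $I$, $f$ induces a bijection $\phi$ from $I/J\simeq Z$ to $I'/J'\simeq Z'$. We have shown that $\phi$ conjugates all translations to maps commuting with the translations of $W'$. So $\phi^{-1}$ conjugates the translations of $W'$ to translations. Exchanging $f$ and $f^{-1}$, we find that $\beta_w$ is constant on each coset of $I'$ when $w\in W$.

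Consequently, the commutator of $\psi_w$ with a left translation by an element of $I'$ preserves each coset $yJ'$. It is Lipschitz and $J'^\circ=1$, so it is the identity by Lemma \ref{lem:rigid}. Hence $b_w$ itself is constant on the cosets of $I'$, and $w\mapsto b_w(y)$ is additive. By Lemma \ref{lem:line} it is linear with values in $Z'$. By \eqref{eq:b}, the linear map $w\mapsto b_w(yg)-b_w(y)$ is then bounded, hence zero. So $f(xw)=f(x)A(w)$ for an injective linear map $A:W\to Z'$, and $f$ carries $W$ to $A(W)$.

For complete chains, $W=Z$ is the line in which $K_{i+1}$ meets the center, and its image is $Z'$. The last assertion follows.
\end{proof}

\subsection{Averaging}
For an internal probability measure $m$ on $\st G$, put
\[
(f*m)(g)=\int f^x(g)\,dm(x).
\]

\begin{proposition}\label{prop:average}
Let $f:G\to G'$ be an equivalence with $f(1)=1$, carrying a central chain $(F_i)$ to a central chain $(F_i')$.
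\begin{enumerate}
\item Assume that $F_i=F_{i-1}\oplus kz_i$ for weight vectors $z_1,\dots,z_n$. Let $m$ be the law of $(s_1z_1)\cdots(s_nz_n)$, where the $s_i$ are independent and uniform in $[0,T^{\eps_i}]$. If the real numbers $\eps_1,\dots,\eps_n>0$ are chosen successively small enough, then $f*m$ induces a graded isomorphism $G\to G'$. The same $\eps_i$ serve for an internal family of such maps with common Lipschitz constants.
\item If every $G'_\lambda$ is abelian, then $G$ and $G'$ are isomorphic graded groups.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be $L$-Lipschitz. By induction on $i$ we construct a probability measure $m$ on $\st F_i$ such that $h=f*m$ has the following properties over $k$.
\begin{itemize}
\item[(a)] $h$ is $L$-Lipschitz, and $h^y=\int f^{xy}\,dm(x)$ for all $y\in G$.
\item[(b)] $h\equiv f$ modulo $F_i'$.
\item[(c)] $h(xa)=h(x)A(a)$ for all $x\in G$, $a\in F_i$, where $A:F_i\to F'_i$ is a graded isomorphism.
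\end{itemize}
For $i=0$ take the Dirac mass at $1$. At the last index, (c) is the conclusion.

Assume these properties for $i$. By (c), $h^{xa}(g)=A(a)^{-1}h^x(g)A(g^{-1}ag)$ for $a\in F_i$. This is a bounded polynomial in $a$, so it is constant:
\begin{equation}\label{eq:conj}
h^{xa}=h^x,\qquad h^x(g)^{-1}A(a)h^x(g)=A(g^{-1}ag)\qquad(a\in F_i).
\end{equation}
Let $M$ be the centralizer of $F_i'$ in $F_{i+1}'$, an ideal of $G'$. By (b) and \eqref{eq:conj},
\begin{equation}\label{eq:M}
h^a(g)\in h(g)M\qquad(a\in F_{i+1},\ g\in G).
\end{equation}
The subgroup $M\cap F_i'$ is central in $M$. It has codimension at most $1$ in case (1), and contains all weight spaces of $M$ but one in case (2). So $M$ is abelian. Brackets with two entries in $M$ therefore vanish. Hence the cosets $xM=x+M$ are affine subspaces, and \emph{the product $xM\times yM\to xyM$ is an affine map}.

Let $U$ be a graded complement of $F_i$ in $F_{i+1}$. Let $\mu$ be uniform on a cube of side $\ell=T^\eps$ in $\st U$, within $T^{2\eps}$ of the origin. In case (1) take the segment $[0,\ell]z_{i+1}$. By Lemma \ref{lem:unif}, if $\eps$ is small then the relations above hold with uniformly negligible errors when the base-point ranges over this cube.

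Put $\bar h=h*\mu$. Integrating $h^a(yg)=h^a(y)h^{ay}(g)$, and using \eqref{eq:M} and the affine property, gives
\[
\bar h^y=\int h^{ay}\,d\mu(a)=\iint f^{xay}\,dm(x)\,d\mu(a).
\]
As balls are convex, $\bar h$ is $L$-Lipschitz. So (a) and (b) hold at rank $i+1$ for the convolution of $m$ and $\mu$.

Let $b\in F_{i+1}$, with $b\equiv w\in U$ modulo $F_i$. Then $h^{ab}=h^{a+w}$ by \eqref{eq:conj}. Translation by $w$ changes $\mu$ negligibly in total variation, so $\bar h^b=\bar h$. Thus $\bar h(bg)=\bar h(b)\bar h(g)$. The restriction $B$ of $\bar h$ to $F_{i+1}$ is a homomorphism to $F'_{i+1}$ extending $A$, and
\[
\bar h^x(b)=\bar h(x)^{-1}B(xbx^{-1})\bar h(x)\qquad(b\in F_{i+1}).
\]
Both $B$ and this homomorphism are Lipschitz, so both are graded by Lemma \ref{lem:line}. Conjugations only add terms of higher weight. Hence $\bar h^x(b)=B(b)$.

To obtain (c) it remains to make $B$ invertible modulo $F_i$. The map $f$ induces an equivalence $\phi$ from $U\simeq F_{i+1}/F_i$ to $F'_{i+1}/F'_i$. These spaces have the same dimension $d$ and the same weight, so $\phi$ is biLipschitz for Euclidean norms. Modulo $F_i'$,
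\[
B(w)=\int\bigl(\phi(a+w)-\phi(a)\bigr)\,d\mu(a).
\]
In case (1) this gives $B(z_{i+1})\approx\phi(\ell z_{i+1})/\ell$, which is not negligible.

In case (2) we choose the position of the cube. After convolution at a suitable negligible scale, the representatives of $\phi^{\pm1}$ are smooth and have moderate Lipschitz constants on a ball whose radius is a positive power of $T$. Let $\phi_\ell(a_0)$ be the mean of $\phi$ on the cube with corner $a_0$. The second derivatives of $\phi_\ell$ are negligible, so for this cube $B\approx D\phi_\ell(a_0)$. The map $\phi^{-1}\circ\phi_\ell$ moves points by at most $C\ell$, with $C$ moderate. By Brouwer's theorem, the image of the ball of radius $2C\ell$ contains the ball of radius $C\ell$. So its Jacobian is at least $2^{-d}$ in absolute value at some point $a_0$ of the first ball. This choice makes $B$ invertible.

In case (1) the only constraints on the $\eps_i$ come from Lemma \ref{lem:unif}, so they are uniform in families.
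\end{proof}

\section{Differentiation of the boundary map}\label{sec:diff}

Write $N_k=N\otimes k$. For $p=(x,t)\in\st S$ define the rescaled map
\[
f_p(g)=\delta_{-t}\bigl(\varphi(x)^{-1}\varphi(x\,\delta_tg)\bigr).
\]
Then $f_{py}=f_p^y$ for $y\in\st N$, and $f_{pa_\tau}=\delta_{-\tau}\circ f_p\circ\delta_\tau$.

\subsection{Boxes}
A \emph{box} is a left translate $\Omega$ of $\Omega_\ell=\{(y,s)\in\st S:|y|\le1,\ -\ell\le s\le0\}$, where $\ell>0$ and $1/\ell\approx0$. It carries the normalized right Haar measure $dy\,ds$. \emph{Almost all} means all outside an internal set of negligible measure.

Call $q=(y,s)$ \emph{short} if $s$ and $\log(1+|y|)$ are moderate. Short elements form a group. If $q$ is short, then $pq\in\Omega$ for almost all $p\in\Omega$. Indeed $\delta_ty$ is negligible for $t\le-\sqrt\ell$.

\begin{lemma}\label{lem:dense}
Let $P$ be an internal set containing almost all of $\Omega$. For almost all $p$, every $q\in\st S$ with moderate coordinates satisfies $q\approx q_1$ for some $q_1$ with $pq_1\in P$.
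\end{lemma}

\begin{proof}
By Lemma \ref{lem:unif}, the probability that $pq\notin P$ is at most $T^{-\eps}$ for all $|q|\le T^\eps$. Take a real $\eps'>0$ much smaller than $\eps$. By Fubini, for almost all $p$ the set $\{q:|q|\le T^{\eps'},\ pq\notin P\}$ has negligible volume. So it contains no ball of nonnegligible radius.
\end{proof}

An \emph{observable} is an internal function $D:\st S\to\st\R$ bounded by a moderate constant. Write $D\sim D_1$ if $D\approx D_1$ at almost all points of $\Omega$. Equivalently, $\|D-D_1\|_2\approx0$. Call $D$ \emph{almost constant} if $D\sim c$ for some constant $c$. Put $(qD)(p)=D(pq)$. Short elements preserve means and $L^2$ norms up to negligible errors.

\begin{lemma}\label{lem:diff}
Let $D$ be an observable, and $I$ an interval of moderate numbers whose length is a positive real number. Assume that
\begin{enumerate}
\item $gD\sim D$ for all $g\in\st N$ with $|g|\le1/T$;
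\item for each $\tau\in I$ there is an internal measure $\mu$ of mass at most $1$, carried by an internal set of short elements and giving nonnegligible mass to those of height $\tau$, such that $D-\int qD\,d\mu(q)$ is almost constant.
\end{enumerate}
Let $P$ be an internal set containing almost all of $\Omega$. Then there is a box on which $D$ is almost constant, and almost all of whose points lie in $P$.
\end{lemma}

\begin{proof}
Subtract from $D$ its mean. Then $D\sim\int qD\,d\mu$, so
\[
\|D\|_2^2\approx\int\langle qD,D\rangle\,d\mu\approx\int\Bigl(\|D\|_2^2-\tfrac12\|qD-D\|_2^2\Bigr)d\mu .
\]
Hence $\int\|qD-D\|_2^2\,d\mu\approx0$. Let $\Gamma$ be the group of short $q$ such that $qD\sim D$. We have shown that it contains elements of every height in $I$. By the triangle inequality it is stable under powers with moderate exponents.

Choose $q\in\Gamma$ whose height $\tau$ is less than some negative real number. Then $q^j=(y_j,j\tau)$ for $j\ge1$, where $\log(1+|y_j|)$ has a moderate bound independent of $j$. If $g\in\st N$ is short, then $q^jgq^{-j}=y_j(\delta_{j\tau}g)y_j^{-1}$ has norm at most $1/T$ for some moderate $j$. So $g\in\Gamma$ by (1). It follows that $a_\tau\in\Gamma$ for all $\tau\in I$, and then that $\Gamma$ contains all short elements.

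By Lemma \ref{lem:unif}, there is a real $\eps>0$ such that, for $\ell=T^\eps$ and every $q\in\Omega_\ell$, the mean over $p\in\Omega$ of
\[
|D(pq)-D(p)|^2+\mathbf 1_{\{pq\notin P\}}
\]
is at most $T^{-\eps}$. By Fubini, for some $p$ the mean over $q$ is at most $T^{-\eps}$. Take the box $p\Omega_\ell$.
\end{proof}

By putting them in $P$, we keep finitely many almost sure properties each time we change the box. So the lemma can be applied to several observables in turn.

\subsection{A box of equivalences}
Until the end of section \ref{sec:proof}, assume that $\liminf u(r)/\log r=0$. Choose $T$ infinite with $u(T)/\log T$ infinitesimal. Then $e^{Cu(T)}$ is moderate for every real $C$. So at scales $r\ge e^{-CT}$ the constants implicit in $\asymp$ are moderate.

\begin{proposition}\label{prop:box}
After composing $\varphi$ with some internal dilation $\delta_b$, there are a box and $L\in k$ such that, for almost all $p$, the map $f_p$ induces an equivalence $N_k\to N'_k$ with $f_p^{\pm1}$ both $L$-Lipschitz.
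\end{proposition}

\begin{proof}
By \cite[Theorem 2.2]{HK} there are $\sigma\in(0,1)$ and nested Borel partitions of $N$ into cubes, each cube of generation $j$ lying between two concentric balls of radii comparable to $\sigma^j$. Fix a small standard cube $\Delta_0$ near $1$. For $x\in\Delta_0$ in the cube $\Delta$ of generation $j$, let $Y_j(x)=\vol\varphi(\Delta)/\vol\Delta$. This is a positive martingale. By \eqref{eq:round},
\[
Y_j(x)^{1/Q}\asymp R(x,\sigma^j)/\sigma^j.
\]
The numbers $E_j=\int_{\Delta_0}Y_j^{1/Q}$ are nonincreasing by concavity. By Lemma \ref{lem:area} they lie between $T^{-C}$ and $C$ for $T\le j\le3T$.

Let $\ell=\lfloor\sqrt T\rfloor$. Among $\ell$ consecutive intervals of length $\ell$ in this range, one satisfies $E_{j+\ell}\ge(1-T^{-1/3})E_j$. So the same inequality holds for the integrals over some cube $\Delta$ of generation $j$. Choose the dilation so that $Y_j=1$ on $\Delta$. For $j\le i\le j+\ell$, the mean over $\Delta$ of the nonnegative function
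\[
1+(Y_i-1)/Q-Y_i^{1/Q}
\]
is then at most $T^{-1/3}$. As $Q>1$, we get $|Y_i-1|\le1/2$ outside a proportion $CT^{-1/3}$ of $\Delta$. Thus $R(x,e^t)\asymp e^t$ for almost all $(x,t)$ in a box of height comparable to $\ell$, lying under a ball inscribed in $\Delta$.

By Lemma \ref{lem:dense} and \eqref{eq:round}, almost all $p=(x,t)$ satisfy $R(x\,\delta_ty,re^t)\asymp re^t$ whenever $y$, $r$ and $1/r$ are moderate. So $f_p(B(y,r))$ lies between two balls centered at $f_p(y)$, of radii $\asymp r$. Hence $f_p$ induces a bijection $N_k\to N'_k$ which is biLipschitz for $\varrho$. By \eqref{eq:gauges}, passing from $\varrho$ to $\|\cdot\|$ costs a factor $(\log T)^C$, which is moderate.
\end{proof}

\subsection{A complete flag}

\begin{proposition}\label{prop:flag}
There are a box and complete central chains $(F_i)$ in $N_k$ and $(F'_i)$ in $N'_k$, stable under $\alpha$ and $\alpha'$, such that almost all $f_p$ satisfy the conclusion of Proposition \ref{prop:box} and carry $(F_i)$ to $(F_i')$.
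\end{proposition}

\begin{proof}
By Proposition \ref{prop:central}, it is enough to find complete stable chains. We build them by induction, starting from the trivial subgroups. Assume that the equivalences $f_p$ carry a proper stable subgroup $K$ to a stable subgroup $K'$, for all $p$ in an internal set $P$ containing almost all of the box.

By Lemma \ref{lem:carry}, these maps induce equivalences from $G=\Nor(K)/K\ne1$ to $G'=\Nor(K')/K'$, and the two groups have the same lowest weight $\lambda$. Choose $v\in\Nor(K)$ of weight $\lambda$ whose class in $G$ is an eigenvector of $\alpha$. Let $c(p)$ be the class of $f_p(v)$ in $G'$ for $p\in P$, and $c(p)=1$ elsewhere. Its linear coordinates are represented by observables, which satisfy hypothesis (1) of Lemma \ref{lem:diff}.

Let $s=e^{\lambda\tau}\in[1/4,1/2]$, and write $1-s=e^{\lambda\tau'}$. Then $\delta_\tau v\equiv sv$ modulo $K$. Splitting $v$ as $(sv)((1-s)v)$ gives
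\begin{equation}\label{eq:split}
c(p)=\delta_\tau c(pq)\cdot\delta_{\tau'}c(pq'),\qquad q=a_\tau,\quad q'=(sv)a_{\tau'},
\end{equation}
whenever $p,pq,pq'\in P$. Order the coordinates $D_1,D_2,\dots$ of $c$ by increasing weight, and so that $\alpha'$ is triangular. If $D_j$ has weight $\theta\lambda$, then $\theta\ge1$. By \eqref{eq:split},
\[
D_j-s^\theta\,qD_j-(1-s)^\theta\,q'D_j
\]
is almost everywhere a polynomial, with moderate coefficients, in the $qD_i$ and $q'D_i$ for $i<j$. Since $s^\theta+(1-s)^\theta\le1$, Lemma \ref{lem:diff} applies to $D_1,D_2,\dots$ in turn. We reach a box on which $c(p)$ is almost everywhere equal to a fixed $v'\in G'$.

Here $v'\ne1$, since $f_p$ is injective on $G$. For $s=1/2$, \eqref{eq:split} reads $v'=2\delta_\tau v'$. As the eigenvalues of $\alpha'$ are real, this forces $\alpha'v'=\lambda v'$. Lift $v'$ to a vector of weight $\lambda$.

By Lemma \ref{lem:dense}, for almost all $p$, every $x\in N_k$ and $s>0$ in $k$ have representatives such that $c(p\,x\,a_\tau)=v'$, where $s=e^{\lambda\tau}$. This means that $f_p^x(sv)\in(sv')K'$. So almost all $f_p$ carry $K+kv$ to $K'+kv'$. These subgroups are stable and normalize $K$ and $K'$.
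\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Let $P$ be an internal set containing almost all of the box, on which the conclusion of Proposition \ref{prop:flag} holds. Apply Proposition \ref{prop:average}(1) to the family $(f_p)_{p\in P}$. We get one measure $m$ such that each $f_p*m$ induces a graded isomorphism. It remains to find one which intertwines $\alpha$ and $\alpha'$.

For $p\in P$, let $A_p$ be the graded part of the internal linear map which agrees with $f_p*m$ on a fixed real basis. Put $A_p=0$ for $p\notin P$. By Lemma \ref{lem:unif} there is a real $\eta>0$ such that
\begin{equation}\label{eq:eta}
|(f_p*m)(g)-A_pg|\le T^{-\eta}\qquad(p\in P,\ |g|\le1).
\end{equation}
We may assume that $\eps_1$ was chosen so small that the following holds, again by Lemma \ref{lem:unif}. For $p\in P$, $|w|\le1$ and $x$ in a ball containing all the base-points used below, $f_p^x(w)$ has a moderate bound, and $f_p^{gx}(w)\approx f_p^x(w)$ when $|g|\le1/T$. So the entries of $A_p$ are observables satisfying hypothesis (1) of Lemma \ref{lem:diff}.

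Let $\tau\in[\eps\log T,\eps\log T+1]$, where $\eps>0$ is real and much smaller than $\eta$ and $\eps_n$. We claim that $m$ is invariant under $x\mapsto x\,\delta_{-\tau}y$, up to a negligible total variation, for all $y$ in its support.

Use the coordinates $x=(s_1z_1)\cdots(s_nz_n)$. The $F_i$ form an $\alpha$-stable central chain. So this map adds to $s_i$ a term of size at most $e^{-\tau}T^{\eps_i}$, plus a polynomial in the coordinates of $x$ and $y$ of index $>i$. The polynomial has bounded degree and moderate coefficients. The map therefore preserves Lebesgue measure. It moves $s_i$ by a negligible fraction of $T^{\eps_i}$, provided that $\eps_{i+1}/\eps_i$ was chosen small enough. This proves the claim.

For $|w|\le1$ and almost all $p$, we deduce
\begin{align*}
\delta_\tau A_{pa_\tau}\delta_{-\tau}w
&\approx\delta_\tau(f_{pa_\tau}*m)(\delta_{-\tau}w)=\int f_p^{\delta_\tau x}(w)\,dm(x)\\
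&\approx\iint f_p^{(\delta_\tau x)y}(w)\,dm(y)\,dm(x)\approx\int A_{p\,\delta_\tau x}\,w\,dm(x).
\end{align*}
The first step uses \eqref{eq:eta} and the smallness of $\eps$. The last uses Fubini: for almost all $p$, one has $p\,\delta_\tau x\in P$ outside an $m$-negligible set of $x$. The computation is valid on any box almost all of whose points lie in $P$.

On graded linear maps, the operator $\beta A=\alpha'A-A\alpha$ is nilpotent, and $\delta_\tau A\delta_{-\tau}=e^{\tau\beta}A$. Take coordinates $D_1,D_2,\dots$ of $A_p$ in which $\beta$ is triangular. If the $D_i$ with $i<j$ are almost constant, then the computation shows that
\[
D_j-\int\bigl(a_{-\tau}\cdot\delta_\tau x\bigr)D_j\,dm(x)
\]
is almost constant. The elements $a_{-\tau}\cdot\delta_\tau x$ are short, of height $-\tau$. So Lemma \ref{lem:diff} applies to each coordinate in turn.

On the final box, $A_p$ is almost everywhere equal to a fixed graded isomorphism $A:N_k\to N'_k$, and $e^{\tau\beta}A=A$. Since $\tau\ne0$ in $k$ and $\beta$ is nilpotent, $\alpha'A=A\alpha$. By Tarski's principle there is a Lie algebra isomorphism over $\R$ with this property. It extends to an isomorphism $S\to S'$. \qed

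\section{Arbitrary sublinear errors}

Now $u$ is any admissible function, so the constants in $\asymp$ are only $r^{o(1)}$. Differentiation is no longer available, but section 2 still applies. Let $H$ and $H'$ be the subgroups generated by $N_1$ and $N'_1$.

\subsection{Control of scales}

\begin{lemma}\label{lem:height}
One has $H=N$ if and only if $H'=N'$. If $H\ne N$, then $\varrho(\varphi x,\varphi y)=\varrho(x,y)^{1+o(1)}$ as $\varrho(x,y)\to0$, uniformly near $1$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_{H'}$. By Lemma \ref{lem:pi}(2) and \eqref{eq:gauges}, there is $\kappa\in(1,Q]$ such that $|\pi(yg)-\pi(y)|\le C\varrho(g)^\kappa$ near $1$. Let $v\in N_1$ be small, and put $r=\varrho(v/n)=n^{-1+o(1)}$. Cut $v$ into $n$ parts. Lemma \ref{lem:area} and H\"older's inequality give
\[
\int_B|\pi\varphi(xv)-\pi\varphi(x)|\,dx\le n\,r^{\kappa-o(1)}\longrightarrow0 .
\]
So $\pi\varphi(xv)=\pi\varphi(x)$. Small elements of $H$ are products of boundedly many small elements of $N_1$. Applying the same argument to $\varphi^{-1}$, we see that two points near $1$ are in the same coset of $H$ if and only if their images are in the same coset of $H'$. This proves the first assertion.

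Assume $H\ne N$. Choose $g\in\Nor(H)$ such that $gH$ is at $\varrho$-distance $1$ from the identity, and let $g_r=\delta_{\log r}g$. Every point of $xH$ is at distance exactly $r$ from $xg_rH$. Put $y=\varphi(x)$ and $y_r=\varphi(xg_r)$. Choose a small $v'\ne0$ with $\alpha'v'=v'$, and let $x_s=\varphi^{-1}(y(sv'))\in xH$ for $0\le s\le1$. By \eqref{eq:round}, $R(x_s,r)$ is comparable to the distance from $y(sv')$ to $y_rH'$. So, by Lemma \ref{lem:pi}(1) and \eqref{eq:gauges},
\[
R(x_s,r)=r^{o(1)}\bigl\|\pi\bigl((sv')^{-1}y^{-1}y_r\bigr)\bigr\| .
\]
The coordinates of the vector on the right are polynomials in $s$ of bounded degree. By Markov's inequality, such a polynomial is at least half its maximum in absolute value on a subinterval of $[0,1]$ whose length is bounded below. Apply this to the coordinate which dominates at $s=0$. On the resulting interval, $R(x_s,r)\ge r^{o(1)}R(x,r)$.

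By \eqref{eq:round}, we can cut this interval into $n=r^{o(1)}/R(x,r)$ parts so that consecutive points $x_s$ are within $\varrho$-distance $r$. They are then within Riemannian distance $r^{1-o(1)}$. The distance between the two extreme points is bounded below, so $nr^{1-o(1)}\ge c>0$. Hence $R(x,r)\le r^{1-o(1)}$. The same holds for $\varphi^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:all}}
Define $K_0=1$. Let $K_{i+1}/K_i$ be the subgroup generated by the lowest weight space of $\Nor(K_i)/K_i$, until $N$ is reached. Call these quotients the \emph{blocks} of $N$, and define those of $N'$ likewise.

We claim that corresponding blocks have the same lowest weight, the same dimension and the same invariant $Q(\cdot)$. If $H=N$, there is only one block on each side. The claim then follows from Lemma \ref{lem:area} and invariance of domain.

Otherwise, take any infinite $T$, and let $p=a_{-\log T}$. At scales between $T^{-2}$ and $T^{-1/2}$, Lemma \ref{lem:height} bounds the distortion of $\varphi^{\pm1}$ by a moderate constant. So $f_p$ induces an equivalence $f:N_k\to N'_k$. By Lemma \ref{lem:carry}(1) and (2), $f$ carries each $K_i\otimes k$ to $K'_i\otimes k$. It induces equivalences between the blocks, and the claim follows from Lemma \ref{lem:carry}(1) and (3).

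Under hypothesis (2), a block with lowest weight $\lambda$ can only have the weights $\lambda$ and $2\lambda$. Their multiplicities are determined by its dimension and its invariant $Q(\cdot)$. Summing over the blocks, $\alpha$ and $\alpha'$ have the same characteristic polynomial.

Under hypothesis (1), each block of $N'$ has a single weight $\lambda$. The corresponding block $C$ of $N$ has lowest weight $\lambda$ and satisfies $Q(C)=\lambda\dim C$. So it has a single weight too. If $H=N$, both groups are abelian of weight $1$, and we are done. Otherwise $f$ carries a chain to a chain. Propositions \ref{prop:central} and \ref{prop:average}(2) give a graded isomorphism over $k$, hence one over $\R$. It intertwines the semisimple parts of $\alpha$ and $\alpha'$, so $S_\infty\simeq S'_\infty$. \qed

\end{document}
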